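\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\br}{\mathbf r}
\newcommand{\fq}{\mathfrak q}
\newcommand{\wZ}{\widehat Z}
\newcommand{\Zc}{Z_{\rm con}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
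\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Blowup equations for toric Calabi--Yau threefolds]
{Flux sums of refined partition functions\\ of toric Calabi--Yau threefolds and\\ blowup equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang, Sun and Wang conjectured that the refined topological string partition function of a local Calabi--Yau threefold satisfies blowup equations. These express a bilinear sum over fluxes as a multiple of the partition function. We prove such equations for all smooth semi-projective toric Calabi--Yau threefolds, with any number of loops in the toric diagram. More precisely, we give a necessary and sufficient condition for a class of fluxes to satisfy a blowup equation, and exhibit such classes on every threefold. As applications, we prove the three conjectured equations of local $\bP^2$, classify the blowup equations of local del Pezzo surfaces of degree at least three, and find a toric threefold which has vanishing equations but no unity equation.
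\end{abstract}

\maketitle

\section{Introduction}

The topological vertex \cite{akmv} computes the Gromov--Witten invariants of a toric Calabi--Yau threefold from a planar trivalent graph. When the graph has loops, the natural equations involve a sum over fluxes through the loops \cite{adkmv}. For the canonical bundle of a toric surface $S$, Wang, Yang and Zhou \cite{wyz} constructed this sum and proved its KP integrability. Its $N$-th term is the partition function with shifted K\"ahler parameters, multiplied up to a phase by
\begin{equation}\label{eq-wyz}
(Q_1\cdots Q_M)^{N^2/2}\, q^{K_S^2\, N(4N^2-1)/24}.
\end{equation}
They singled out this factor for further study.

The same factor appears in the main conjectural equations of the \emph{refined} partition function $Z(q_1,q_2;Q)$ of \cite{ikv,no}. These have the form
\begin{equation}\label{eq-blowup}
\wZ_\br:=\sum_{\bn\in\br}W(\bn)\,
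Z\Big(q_1,\frac{q_2}{q_1};Qq_1^{\bn}\Big)\,
Z\Big(\frac{q_1}{q_2},q_2;Qq_2^{\bn}\Big)=\Lambda_\br\cdot Z(q_1,q_2;Q).
\end{equation}
Here the flux $\bn$ runs over a coset $\br$, called an $\br$-field, of the lattice spanned by the compact toric divisors $D_v$. The weight $W(\bn)$ is a monomial generalizing \eqref{eq-wyz}; see \S\ref{sec-flux}.

We call a curve class $\beta$ \emph{neutral} if $D_v\cdot\beta=0$ for all compact $D_v$, and \emph{nonnegative} if $D_v\cdot\beta\ge0$ for all compact $D_v$. The content of \eqref{eq-blowup} is that $\Lambda_\br$ involves only neutral classes. In physical terms, it depends only on the mass parameters. Equation \eqref{eq-blowup} is then called a \emph{blowup equation}. It is a \emph{vanishing} equation if $\Lambda_\br=0$, and a \emph{unity} equation otherwise.

For Nekrasov's instanton sums, such equations are due to Nakajima--Yoshioka \cite{ny,ny3} and G\"ottsche--Nakajima--Yoshioka \cite{gny}. They come from moduli of sheaves on the blowup of $\bC^2$. Following work on quantum mirror curves \cite{swh,gg}, Huang, Sun and Wang \cite{hsw} conjectured that every local Calabi--Yau threefold has blowup equations, whether or not it comes from a gauge theory. They also proposed that the relevant $\br$-fields can be read off from classical intersection numbers. Recently Zhao \cite{zhao} proved the equations for the local Hirzebruch surfaces $\bF_0,\bF_1,\bF_2$ by reducing them to the formulas of Nakajima--Yoshioka. He obtained those of local $\bP^2$ conditionally on two conjectures. The Nekrasov--Shatashvili limit of the vanishing equation of a local surface is studied in \cite{fgz}.

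In this paper we treat all toric threefolds. Throughout, $X$ is given by a regular unimodular triangulation of a convex lattice polygon $\Delta$, so that the compact divisors $D_v$ correspond to the interior lattice points $v$. Our main result is:

\begin{Theorem}\label{thm-main}
Let $G\neq0$ be a linear combination of $Z$ and finitely many $\wZ_\br$, with neutral series as coefficients. For any generic K\"ahler class, the class of the leading term of $G$ is nonnegative.

Consequently, $\br$ satisfies a blowup equation if and only if every nonnegative class occurring in $\wZ_\br/Z$ is neutral.
\end{Theorem}

A flux $\bn$ defines a line bundle $L_v(\bn)=\bn|_{D_v}+\frac12K_{D_v}$ on each compact divisor. Write $\chi_v(\bn)$ for its Euler characteristic. We obtain a criterion which uses only intersection numbers.

\begin{Corollary}\label{cor-classical}
Let $-\sum_v b_vD_v$ be nef, with all $b_v>0$. If $\sum_vb_v\chi_v(\bn)\ge0$ for all $\bn\in\br$, then $\br$ satisfies a blowup equation. If the inequality is always strict, this is a vanishing equation. The criterion may be applied on any regular unimodular triangulation of $\Delta$.
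\end{Corollary}

This gives blowup equations in every genus.

\begin{Theorem}\label{thm-exist}
Let $c$ be a coset of $2\bZ^2$ in $\bZ^2$, and let $\br$ contain the flux $\pm\frac12\sum_{u\in c\cap\Delta}D_u$. Then $\br$ satisfies a vanishing equation if $c$ contains an interior point of $\Delta$, and a unity equation otherwise.
\end{Theorem}

Thus every $X$ with a compact divisor has a vanishing equation. Unity equations need not exist: in \S\ref{sec-13} we show that all $\br$-fields on a crepant resolution of $\bC^3/\bZ_{13}$ are vanishing. For local del Pezzo surfaces, including non-toric ones, we get a complete list.

\begin{Theorem}\label{thm-dp}
Let $S$ be a del Pezzo surface with $K^2\ge3$. The $\br$-fields of its canonical bundle correspond to the classes $C\in\Pic(S)$ with $0\le-K\cdot C<K^2$, by $\bn=-C-K/2$. The field satisfies a vanishing equation if $C=0$, a unity equation if $C^2+K\cdot C=-2$, and no blowup equation otherwise. In the unity case, $\Lambda_\br=W(\bn)$ if $K\cdot C\ne0$, and $\Lambda_\br=(1-q_1q_2Q^C)W(\bn)$ if $K\cdot C=0$.
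\end{Theorem}

For local $\bP^2$ this gives three equations, which determine $Z$; see \S\ref{sec-p2}. We do not address the further expectation of \cite{hsw} that blowup equations determine $Z$ for every $X$.

Our method treats one compact divisor at a time. The ratio $\wZ_\br/Z$ is invariant under flops, and shrinking $D_v$ turns it, after some flops, into a Hirzebruch surface or into $\bP^2$. In the first case $Z$ is a sum of rank two instanton sums with insertions. We prove that these satisfy a residue relation of Zamolodchikov type, and that the flux sum preserves the relation. The leading coefficient of $G$ is therefore a symmetric Laurent polynomial in the Coulomb parameter, which gives $D_v\cdot\beta\ge0$. The case of $\bP^2$ is reduced to $\bF_1$ by one more flop. The statement of Theorem \ref{thm-main} is suggested by the physical expectation that general flux sums compute Wilson loops \cite{kkk}.

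The paper is laid out as follows. In \S\ref{sec-pre} we fix notation and define $Z$. In \S\ref{sec-vertex} we derive the refined Feynman rules and the flop formula, and in \S\ref{sec-flux} we construct the flux sums. The residue relation is the subject of \S\ref{sec-res}. The general results are proved in \S\ref{sec-proof}, and the last two sections treat the examples.

\section{Preliminaries}\label{sec-pre}

In this section we collect notation for toric geometry and characters, and recall the refined partition function.

\subsection{Toric Calabi--Yau threefolds}

A curve class $\beta$ is an affine relation among the lattice points $u\in\Delta$, with coefficients $\beta_u=D_u\cdot\beta$. We allow rational classes. A divisor $\omega=\sum\omega_uD_u$ is a function on the lattice points, and affine functions pair trivially with curves.

Each interior edge $e$ of the triangulation gives a compact curve $C_e$, and these curves generate the effective classes. If $e=[(0,0),(1,0)]$ and the adjacent triangles have apexes $(j,1)$ and $(j',-1)$, put $k_e=j+j'-1$. Then $C_e$ has coefficient $1$ at both apexes, $k_e-1$ at $(0,0)$, and $-k_e-1$ at $(1,0)$.

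We call $\omega$ \emph{generic} if its values are linearly independent over $\bQ$. The functions for which every lattice point is a vertex of the lower convex hull form an open convex cone. A generic function in this cone is K\"ahler for exactly one unimodular triangulation. Along a generic segment in the cone, the triangulation changes by \emph{flops}, each of which switches the diagonal of a unimodular parallelogram. We call $\Delta$ \emph{primitive} if all its sides have lattice length one.

Put $\bK=\bQ(q_1^{1/2},q_2^{1/2})$ and
\[
\kappa=q_1q_2,\qquad p=(q_1/q_2)^{1/2},\qquad M=(1-q_1)(1-q_2).
\]
Let $\cR_\omega$ be the ring of series $\sum c_\beta Q^\beta$ over $\bK$ with finitely many terms below any given value of $\omega\cdot\beta$. For generic $\omega$, a nonzero series has a unique \emph{leading term}, the one minimizing $\omega\cdot\beta$. The coefficients in Theorem \ref{thm-main} are taken in $\cR_\omega$. We call $\beta$ \emph{$v$-neutral} if $\beta_v=0$.

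\subsection{Characters and vertex operators}

Let $H=\sum n_ih_i$ be a finite integer combination of monomials. We write $\bar H=\sum n_ih_i^{-1}$, $\rk H=\sum n_i$, $\det H=\prod h_i^{n_i}$, and
\[
[H]=\prod(h_i^{1/2}-h_i^{-1/2})^{n_i}.
\]
In $[H]'$ the trivial monomial is omitted. The plethystic exponential $\Exp[H]=\prod(1-h_i)^{-n_i}$ satisfies
\begin{equation}\label{eq-exp}
\Exp[H]=(-1)^{\rk H}(\det H)^{-1/2}[H]^{-1},\qquad \Exp[\bar H]=(\det H)^{1/2}[H]^{-1}.
\end{equation}
We use the vertex operators with $\langle\lambda|\Gamma_-[H]|\mu\rangle=\langle\mu|\Gamma_+[H]|\lambda\rangle=s_{\lambda/\mu}[H]$, and the energy operator $L_0|\lambda\rangle=|\lambda|\,|\lambda\rangle$. One has $\Gamma_+[H]\Gamma_-[H']=\Exp[HH']\,\Gamma_-[H']\Gamma_+[H]$.

Regard a partition $\nu$ as a set of monomials $b=q_1^iq_2^j$ with $i,j\geq0$, and put
\[
I_\nu=1-M\sum_{b\in\nu}b,\qquad f_\nu=\prod_{b\in\nu}\kappa^{1/2}b,\qquad N_{\mu\nu}=\kappa\,\frac{1-\bar I_\mu I_\nu}{M}.
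\]
The character $I_\nu$ is the sum of the addable boxes minus $\kappa$ times the sum of the removable boxes. It is standard \cite{ny} that $N_{\mu\nu}$ is a sum of $|\mu|+|\nu|$ monomials, and that
\[
N_{\nu\nu}=\sum_{b\in\nu}\big(q_1^{l_1+1}q_2^{-l_2}+q_1^{-l_1}q_2^{l_2+1}\big),
\]
where $l_i$ counts the boxes beyond $b$ in the direction $q_i$. Expanding the definition gives
\begin{equation}\label{eq-det}
\bar N_{\mu\nu}=\kappa^{-1}N_{\nu\mu},\qquad \det N_{\mu\nu}=\kappa^{(|\mu|+|\nu|)/2}f_\nu/f_\mu .
\end{equation}

\subsection{The refined partition function}

Let $A$ be the two-dimensional torus preserving the volume form of $X$. At the fixed point given by a triangle $\tau$, the coordinates have $A$-weights $x_1,x_2,x_3$, the gradients of the barycentric coordinates of $\tau$. For a torus-fixed proper subscheme $Y$ of dimension at most one, the virtual tangent character is \cite{mnop}
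\[
T_Y=\sum_\tau\frac{1-P_\tau\bar P_\tau}{\delta_\tau},\qquad \delta_\tau=(1-x_1)(1-x_2)(1-x_3),
\]
where $P_\tau/\delta_\tau$ is the character of the ideal of $Y$ on the chart $\tau$.

A \emph{slope} $\sigma$ is a translation-invariant total order on the weight lattice. Let $\ind(Y)$ be the rank of the positive part of $T_Y$. Following Nekrasov--Okounkov \cite{no}, define
\[
Z^\sigma(X)=\frac{\sum_Y\wt(Y)\,Q^{[Y]}}{\sum_{[Y]=0}\wt(Y)},\qquad
\wt(Y)=(-p)^{\chi(\mathcal O_Y)}(-\kappa^{1/2})^{\ind(Y)}.
\]
This is a limit of the reduced K-theoretic Donaldson--Thomas series. We use the following rigidity theorem.

\begin{Theorem}[\cite{no,arb}]\label{thm-rigid}
If $\sigma$ and $\sigma'$ give the same sign to the tangent weight of every noncompact torus-invariant curve of $X$, then $Z^\sigma(X)=Z^{\sigma'}(X)$.
\end{Theorem}

\section{The Refined Topological Vertex and Flops}\label{sec-vertex}

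In this section we prove the properties of $Z^\sigma$ that we need. The Feynman rules are those of \cite{ikv}, in the operator form of \cite{afs}. Their relation to $Z^\sigma$ is due to \cite{no,arb}. We include a derivation because we need the exact monomial factors, also when some vertices have no preferred leg.

\subsection{Feynman rules}

Let $\sigma$ order the weights first by their horizontal and then by their vertical component. A triangle with a horizontal side has \emph{type} I if it lies above that side, and type II if it lies below. Put
\[
\Phi^{\rm I}_\nu=\Gamma_-\Big[\frac{I_\nu}{1-q_1}\Big]\Gamma_+\Big[\frac{-\bar I_\nu}{1-q_2}\Big],\qquad
\Phi^{\rm II}_\nu=\Gamma_-\Big[\frac{-\kappa^{1/2}I_\nu}{1-q_1}\Big]\Gamma_+\Big[\frac{\kappa^{1/2}\bar I_\nu}{1-q_2}\Big].
\]

\begin{Proposition}\label{prop-rules}
The series $Z^\sigma(X)$ is a sum over partitions on the interior edges, with the empty partition on the boundary edges. Each summand is the product of:
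\begin{enumerate}
\item $\big((-1)^{k_e}Q^{C_e}\big)^{|\nu|}f_\nu^{k_e}/[N_{\nu\nu}]$ for each horizontal edge $e$ with partition $\nu$;
\item $Q^{|\lambda|C_e}$ for each other edge $e$ with partition $\lambda$;
\item $\langle\lambda|\Phi_\nu|\mu\rangle$ for each triangle of type {\rm I} or {\rm II}, with $\lambda,\nu,\mu$ on its right, horizontal and left sides;
\item a factor independent of $Q$, which depends only on the remaining triangles and the partitions on their sides.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $Y_e$ be the curve $C_e$ thickened by its partition. By \cite{mnop}, $\wt(Y)$ is the product of the $\wt(Y_e)$ and of vertex factors $\wt(\pi)$, one for each three-dimensional partition $\pi$. In this normalization $\wt(\pi)=1$ if $\pi$ is a single cylinder.

\emph{Adding a box.} Consider a triangle of type I. Let $x_+$, $x_-$ and $z$ be the weights belonging to its right vertex, left vertex and apex. Then $x_+x_-z=1$, the horizontal components are $1,-1,0$, and $z$ is positive. Slice $\pi$ by the horizontal component $h$, and let $P_h$ be the rank of the part of $P=P_\tau$ in slice $h$. Setting $z=1$ shows that $P_h$ counts the addable minus the removable boxes of $\nu$ on the diagonal $h$. Hence $s(r)=\sum_hP_h\sgn(r-h)$, for $r\in\bZ+\frac12$, is the slope $\pm1$ of the boundary of $\nu$.

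Adding a box $b$ in slice $h$ adds $b\bar P-\bar bP+\delta_\tau$ to $T_Y$. So it adds $\sum_{m\in P}\sgn(b/m)-1$ to the index. The other slices contribute $\frac12(s(h+\frac12)+s(h-\frac12))$ to this sum. In slice $h$, each cell $(i,j)$ contributes to $P$ the four monomials
\[
x_+^ix_-^j\big(z^{\pi(i,j)}-z^{\pi(i-1,j)}-z^{\pi(i,j-1)}+z^{\pi(i-1,j-1)}\big).
\]
Here the height $\pi(i,j)$ is infinite on $\nu$ and outside the quadrant, and the corresponding terms are absent. If we count the absent terms as monomials larger than $b$, the four signs cancel in every cell except the one under $b$, where they add up to $1$. The absent terms have total multiplicity $-P_h$, so slice $h$ contributes $1-P_h$. Altogether the index changes by $s(h-\frac12)$. For type II the same computation gives $s(h+\frac12)$. Thus a box has weight $q_1$ or $q_2^{-1}$, according as this sign is $+$ or $-$.

\emph{Infinite legs.} Deleting the slices $\pm h>R$ adds terms $c_\pm$ to $P$, each depending only on one leg. Let $P_\mu$ and $P_\lambda$ be the values of $P$ for the cylinders along $x_+$ and $x_-$. Apart from terms depending on a single leg, the vertex character changes by
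\[
c_+(\bar P-\bar P_\mu)/\delta_\tau,\qquad c_-(\bar P-\bar P_\lambda)/\delta_\tau,\qquad c_+\bar c_-/\delta_\tau
\]
and their duals, up to sign. Each of these is a Laurent polynomial of rank zero, and for large $R$ all its weights have the same sign. So they do not affect the index, and truncation changes $\wt(\pi)$ by a function of $\lambda$ times a function of $\mu$.

\emph{The vertex.} Consecutive slices interlace in the direction given by $s(r)$. As in \cite{orv}, the sum over $\pi$ is therefore a matrix element of a product of vertex operators, one for each $r$. In type I the arguments of the $\Gamma_-$ add up to $I_\nu/(1-q_1)$, and those of the $\Gamma_+$ to $-\bar I_\nu/(1-q_2)$. In type II these are multiplied by $q_1$ and $q_2$ respectively, and the slices are transposed. After normal ordering and division by the empty vertex, we get
\[
h_\nu\cdot\frac{\langle\lambda|\Phi_\nu|\mu\rangle}{\langle\lambda|\Phi_\emptyset|\emptyset\rangle_0\,\langle\emptyset|\Phi_\emptyset|\mu\rangle_0},
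\qquad
h^{\rm I}_\nu=\prod_{b\in\nu}\frac1{1-q_1^{l_1}q_2^{-l_2-1}},\quad
h^{\rm II}_\nu=\prod_{b\in\nu}\frac1{1-q_1^{l_1+1}q_2^{-l_2}}.
\]
The subscript $0$ denotes the lowest term in $p$. The denominator is forced by the normalization of single cylinders.

\emph{Non-horizontal edges.} The character $T_{Y_e}$ is a sum over boxes of $\chi(C_e,\mathcal L)$ minus its dual. Here $\mathcal L=\mathcal N_1^{a+1}\otimes\mathcal N_2^{-l}$, where $\mathcal N_1,\mathcal N_2$ are the normal line bundles and $a,l$ are the arm and leg of the box. Suppose both adjacent triangles have a horizontal side. Let $x$ be the weight $x_+$ of the right one, and let $\mathcal N_1$ belong to the upper end of $e$. The contributions of one box are:
\[
\begin{array}{c|c|c|c}
\text{right, left}&z^{a+l+1}(1-x)\chi(\mathcal L)&\ind&\chi(\mathcal O)\\ \hline
\rm I,\ I&x^{-l}-x^{l+1}&-1&2l+1\\
\rm II,\ II&x^{a+1}-x^{-a}&1&2a+1\\
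\rm I,\ II&x^{-l}-x^{-a}&a-l&a+l+1\\
\rm II,\ I&x^{a+1}-x^{l+1}&l-a&a+l+1
\end{array}
\]
Per box, $\langle\emptyset|\Phi_\emptyset|\lambda\rangle_0$ is $q_2^{-l-1}$ in type I and $-pq_2^{-a}$ in type II. Likewise $\langle\lambda|\Phi_\emptyset|\emptyset\rangle_0$ is $q_1^l$ or $-\kappa^{1/2}q_1^a$. So in all four cases $\wt(Y_e)$ cancels the two denominators.

If the type of one adjacent triangle is changed, the changes of $T_{Y_e}$ and $\chi(\mathcal O_{Y_e})$ do not depend on the other triangle. Hence, when that other triangle has no horizontal side, the leftover factor is independent of the type. It can be put into (4).

\emph{Horizontal edges.} Write $k=k_e$. All weights of $\chi(\mathcal L)$ now have the same sign. By Riemann--Roch, a box contributes $(1+k)l_1-(1-k)l_2+k$ to the index and $(1+k)l_1+(1-k)l_2+1$ to $\chi(\mathcal O)$. Multiplying by $h_\nu^{\rm I}h_\nu^{\rm II}$ gives (1).
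\end{proof}

\subsection{Independence of the slope}

By a \emph{neutral factor} we mean a series in neutral effective classes with constant term $1$.

Let $\Delta\subset\Delta'$ be convex lattice polygons. Choose a strictly convex function which is negative on $\Delta$ and positive at the other lattice points of $\Delta'$. Take its positive part, perturb the positive values generically, and call the result $\varphi$. Extend a K\"ahler class $\omega$ of $X$ to $\Delta'$. For large $R$, the function $\omega+R\varphi$ defines a unimodular triangulation of $\Delta'$ extending that of $\Delta$. We call the resulting threefold $X'$ an \emph{extension} of $X$. The class $\varphi$ is nef on $X'$.

\begin{Lemma}\label{lem-ext}
The part of $Z^\sigma(X')$ of $\varphi$-degree zero is $Z^\sigma(X)$ times a neutral factor. This factor is $1$ if $\Delta$ is primitive. Hence $Z^\sigma(X)$ is independent of $\sigma$ up to a neutral factor, and independent of $\sigma$ if $\Delta$ is primitive.
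\end{Lemma}

\begin{proof}
The interior edges of $\Delta$ have $\varphi$-degree zero, and its boundary edges have positive degree. In degree zero the latter carry empty partitions, so the vertex sum factors into an inner and an outer part.

By genericity, the class of an outer edge of degree zero is supported on $\Delta$. So its two apexes and one endpoint lie in $\Delta$, and the other endpoint has coefficient zero. The class is then a relation among three consecutive points on a side of $\Delta$. It is neutral, and it cannot exist if $\Delta$ is primitive.

If two independent weights are positive for both $\sigma$ and $\sigma'$, take for $\Delta'$ a parallelogram with these normals and apply Theorem \ref{thm-rigid} to $X'$. Any two slopes are joined by a chain of such pairs.
\end{proof}

\subsection{The flop formula}

The partition function of the resolved conifold is \cite{ny}
\[
\Zc(Q)=\sum_\nu\frac{Q^{|\nu|}}{[N_{\nu\nu}]}=\Exp\Big[\frac{\kappa^{1/2}Q}{M}\Big].
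\]
The following computation is essentially that of Taki \cite{taki}.

\begin{Proposition}\label{prop-flop}
Let $\Delta$ be primitive, and let $X^+$ be the flop of $X$ along $C$. Then, as formal series,
\[
Z^\sigma(X)/\Zc(Q^C)=Z^\sigma(X^+)/\Zc(Q^{-C}).
\]
\end{Proposition}

\begin{proof}
By Lemma \ref{lem-ext} we may choose coordinates so that the parallelogram is the unit square, with the triangle of type I on the right in $X$. Let $\mu$ and $\nu$ be the partitions on its bottom and top sides, and put $y=Q^C$ and $H=\kappa^{-1/2}yN_{\mu\nu}$. Normal ordering gives
\[
\Phi^{\rm I}_\mu y^{L_0}\Phi^{\rm II}_\nu=\Zc(y)\Exp[-H]\,O,\qquad
y^{L_0}\Phi^{\rm II}_\nu y^{-L_0}\Phi^{\rm I}_\mu y^{L_0}=\Zc(y^{-1})\Exp[-\bar H]\,O,
\]
with the same operator $O$, whose matrix elements are polynomial in $y$. By \eqref{eq-exp} and \eqref{eq-det},
\[
\Exp[-H]=(-y)^{|\mu|+|\nu|}\,(f_\nu/f_\mu)\,\Exp[-\bar H].
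\]
The flop adds $C$ to the classes of the four sides. It lowers $k_e$ by one at the bottom and raises it by one at the top. So the two sides agree for every choice of the partitions on the other edges.
\end{proof}

Every polygon lies in one of the primitive polygons
\[
\Delta_m=\operatorname{conv}\{(\pm(m^2-j^2),j):\ j\in\bZ,\ |j|\le m\}.
\]
Each $\Delta_m$ has a regular unimodular triangulation in which every triangle has a horizontal side. By Propositions \ref{prop-rules} and \ref{prop-flop}, $Z^\sigma$ has coefficients in $\bK$ for all regular unimodular triangulations of $\Delta_m$. By Lemma \ref{lem-ext}, the following definition therefore makes sense.

\begin{Definition}\label{def-Z}
The refined partition function $Z=Z(q_1,q_2;Q)$ of $X$ is $Z^\sigma(X)$ if $\Delta$ is primitive. In general it is any series over $\bK$ which differs from $Z^\sigma(X)$ by a neutral factor.
\end{Definition}

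The choice only multiplies $\Lambda_\br$ by a neutral factor. We take the $\varphi$-degree zero part of an extension to some $\Delta_m$. With this choice Proposition \ref{prop-flop} holds for every $\Delta$.

\section{Flux Sums}\label{sec-flux}

In this section we define the weights $W(\bn)$ and show that the terms of $\wZ_\br/Z$ are invariant under flops.

\subsection{Construction of the flux sums}

A \emph{flux} is a function $\bn$ on the lattice points $(i,j)\in\Delta$ which equals $ij/2$ plus an integer-valued function plus an affine function. Equivalently,
\[
2\,\bn\cdot C_e\equiv k_e+1\pmod2
\]
for all interior edges $e$. This is the $B$-field condition of \cite{hsw}. It implies that $L_v(\bn)=(\bn+\frac12D_v)|_{D_v}$ is an integral divisor class on $D_v$, which we also regard as a curve class on $X$.

\begin{Definition}\label{def-W}
The weights of an $\br$-field are the monomials $W(\bn)=c(\bn)Q^{\beta(\bn)}$, with $c(\bn)\in\bK^\times$, such that for all interior $v$
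\begin{equation}\label{eq-W}
D_v\cdot\beta(\bn)=-\chi_v(\bn),\qquad
W(\bn+D_v)=-(-\kappa^{1/2})^{-L^2}Q^{-L}\,W(\bn).
\end{equation}
Here $L=L_v(\bn)$, and $L^2$ is computed on $D_v$.
\end{Definition}

For $\mathbf m=\sum m_vD_v$, the recursion is solved by
\[
\frac{W(\bn+\mathbf m)}{W(\bn)}=(-1)^{\sum m_v}(-\kappa^{1/2})^{-\bn^2\mathbf m-\bn\mathbf m^2-\frac13\mathbf m^3+\frac1{12}\sum m_vD_v^3}\;Q^{-\bn\mathbf m-\frac12\mathbf m^2}.
\]
This is compatible with the first condition, because Riemann--Roch gives
\begin{equation}\label{eq-chi}
\chi_v(\bn)=\tfrac12\bn^2D_v+\tfrac18(8-K_{D_v}^2).
\end{equation}
So the weights exist, and they are unique up to a common neutral monomial. For an edge $e=[u,u']$ write $\bn_e=\bn_u-\bn_{u'}$. Since $\sum_uD_u=0$,
\begin{equation}\label{eq-quad}
\beta(\bn)=\text{const}+\tfrac12\sum_e\bn_e^2\,C_e .
\end{equation}

For a series $G$, let $G^{(1)}_\bn$ be the result of the substitutions $(q_1,q_2)\mapsto(q_1,q_2/q_1)$ and $Q^\beta\mapsto q_1^{\bn\cdot\beta}Q^\beta$. Define $G_\bn^{(2)}$ in the same way by $(q_1,q_2)\mapsto(q_1/q_2,q_2)$ and $Q^\beta\mapsto q_2^{\bn\cdot\beta}Q^\beta$. By \eqref{eq-quad}, the sum
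\[
\wZ_\br=\sum_{\bn\in\br}W(\bn)Z^{(1)}_\bn Z_\bn^{(2)}
\]
converges in $\cR_\omega$.

\begin{Remark}
These are the weights of \cite{hsw}. Put $q_i=e^{-\epsilon_i}$ and $Q^{C_e}=(-1)^{k_e+1}e^{-t\cdot C_e}$. The polynomial part of the free energy is
\[
\mathcal F(\epsilon_1,\epsilon_2;t)=-\frac{t^3}{6\epsilon_1\epsilon_2}+\frac{c_2(X)\cdot t}{24}-\frac{(\epsilon_1+\epsilon_2)^2}{24\epsilon_1\epsilon_2}\,\mathrm{eu}(t),
\]
where $\mathrm{eu}$ is linear and $\mathrm{eu}(D_v)$ is the Euler number of $D_v$. Up to a neutral monomial, $W(\bn)$ is $(-1)^{\sum \bn_v}$ times the exponential of
\[
\mathcal F(\epsilon_1,\epsilon_2-\epsilon_1;t+\epsilon_1\bn)+\mathcal F(\epsilon_1-\epsilon_2,\epsilon_2;t+\epsilon_2\bn)-\mathcal F(\epsilon_1,\epsilon_2;t).
\]
If we formally put $\bn=0$, $\mathbf m=-NS$ and $(q_1,q_2)=(q,1)$, the ratio $W(\bn+\mathbf m)/W(\bn)$ becomes \eqref{eq-wyz} up to a phase. So the factor found in \cite{wyz} is the contribution of the classical free energy.
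\end{Remark}

\subsection{Flop invariance}

Write $M_i$ and $\kappa_i$ for the images of $M$ and $\kappa$ under the two substitutions. For $k\ge0$,
\begin{equation}\label{eq-three}
\frac1M-\frac{q_1^k}{M_1}-\frac{q_2^k}{M_2}=\sum_{i,j\ge0,\ i+j<k}q_1^iq_2^j .
\end{equation}

\begin{Proposition}\label{prop-flop2}
With suitably normalized weights, the formal series
\[
W(\bn)Z^{(1)}_\bn Z^{(2)}_\bn/\Zc(Q^C)\qquad\text{and}\qquad W(\bn)Z^{(1)}_\bn Z^{(2)}_\bn/Z
\]
are unchanged by the flop along $C$, where on $X^+$ we divide by $\Zc(Q^{-C})$.
\end{Proposition}

\begin{proof}
Put $k=\bn\cdot C\in\bZ+\frac12$ and $d=\frac12(k^2-\frac14)$. For $k>0$, formula \eqref{eq-three} gives
\[
(\Zc)^{(1)}_\bn(\Zc)^{(2)}_\bn/\Zc=\prod_{i,j\geq0,\ i+j<k-1/2}\big(1-\kappa^{1/2}q_1^iq_2^jQ^C\big).
\]
For $k<0$ one replaces $k$ by $-k$ and inverts $q_1,q_2$. In both cases this product is $(-Q^C)^d\kappa^{dk/3}$ times the corresponding product on $X^+$.

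By Proposition \ref{prop-flop} it remains to check that $W(\bn)(-Q^C)^d\kappa^{dk/3}$ satisfies \eqref{eq-W} on $X^+$. This is clear for those $v$ with $D_v\cdot C=0$. Let $D_v\cdot C=-1$, and put $j=L\cdot C=k-\frac12$. The flop contracts $C\subset D_v$ and replaces $L$ by $L+jC$. So it raises $L^2$ by $j^2$ and $\chi_v$ by $d$. On the other hand, adding $D_v$ to $\bn$ multiplies $(-Q^C)^d\kappa^{dk/3}$ by $(-\kappa^{1/2})^{-j^2}Q^{-jC}$, as required. The case $D_v\cdot C=1$ follows by exchanging $X$ and $X^+$.

Finally, $Z/\Zc$ is supported on classes that are effective on both threefolds. So its inverse is the same series on both sides.
\end{proof}

\section{The Residue Relation along a Ruled Divisor}\label{sec-res}

In this section we study the dependence of $Z$ and of the flux sums on the fiber class of a Hirzebruch surface $D_v$.

Let $\Delta$ be primitive. Suppose that $v=(0,0)$ has exactly four neighbors, namely $(\pm1,0)$, $(j,1)$ and $(j',-1)$, and put $\ell=j+j'$. Let $F$ be the fiber class of $D_v$. Let $C_1$ and $C_2=C_1+\ell F$ be the classes of the right and left horizontal edges at $v$. Define
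\[
x=a^2=Q^F,\qquad \gamma_0=C_1+(\tfrac\ell2-1)F,\qquad \fq=(-1)^\ell Q^{\gamma_0}.
\]
The class $\gamma_0$ is $v$-neutral, and every monomial can be written as $Q^\beta=Q^\gamma a^{-\beta_v}$ with $\gamma$ a $v$-neutral class.

We say that a generic K\"ahler class $\omega$ is in \emph{ruled position} at $v$ if $\omega_*=\omega+\frac12(\omega\cdot F)D_v$ is positive on all edges except the two fibers. We fix such an $\omega$. Note that $\omega_*\cdot\beta=\omega\cdot\gamma$.

\subsection{Instanton sums with insertions}

To a pair of partitions $(\mu,\nu)$ attach the characters
\[
E=a^{-1}I_\mu+aI_\nu,\qquad N(E)=N_{\mu\mu}+N_{\nu\nu}+xN_{\mu\nu}+x^{-1}N_{\nu\mu}.
\]
The \emph{boxes} of $E$ are the monomials in $a^{-1}\mu\cup a\nu$. Let $\cA=\bK[\mathsf p_i:i\in\bZ\setminus0]$, where $\mathsf p_i(E)$ is the signed sum of the $i$-th powers of the monomials of $E$. For $f\in\cA$ put
\[
\cZ[f]=\sum_{\mu,\nu}\mathsf w(E)f(E),\qquad \mathsf w(E)=\frac1{[N(E)]}\prod_{\text{boxes }b}\fq\,(\kappa^{1/2}b)^\ell .
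\]
Finally, put $Z_F=\Exp[-(1+\kappa)x/M]$.

\begin{Lemma}\label{lem-nek}
We have $Z=Z_F\sum_\gamma Q^\gamma\cZ[f_\gamma]$. Here the classes $\gamma$ are $v$-neutral, $\omega\cdot\gamma\to\infty$, and $f_\gamma\in\cA$ after an extension of scalars.
\end{Lemma}

\begin{proof}
Apply Proposition \ref{prop-rules}, with $\mu$ on $C_1$ and $\nu$ on $C_2$. The two upper triangles at $v$ give
\[
\Phi^{\rm I}_\mu x^{L_0}\Phi^{\rm I}_\nu=\Exp\Big[-\frac{x\bar I_\mu I_\nu}{M}\Big]\,a^{L_0}\,\Gamma_-\Big[\frac{E}{1-q_1}\Big]\Gamma_+\Big[\frac{-\bar E}{1-q_2}\Big]a^{L_0}.
\]
The lower ones give a similar formula, with the scalar $\Exp[-\kappa x\bar I_\mu I_\nu/M]$. The matrix elements of $\Gamma_-\Gamma_+$ lie in $\cA$. The factors $a^{L_0}$ make the four edges surrounding $v$ contribute $v$-neutral monomials, and all edges further out are $v$-neutral.

By \eqref{eq-exp} and \eqref{eq-det}, the product of the two scalars is
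\[
Z_F\Exp[xN_{\mu\nu}+x\bar N_{\nu\mu}]=Z_F\,\frac{(-x)^{-|\mu|-|\nu|}f_\mu/f_\nu}{[xN_{\mu\nu}+x^{-1}N_{\nu\mu}]}.
\]
The edges $C_1$ and $C_2$ have $k_e=\ell-1$ and $\ell+1$. Multiplying by their factors gives $Z_F\,\mathsf w(E)$.
\end{proof}

We now recall the simplest of Nekrasov's Dyson--Schwinger equations \cite{nek}. Put
\[
\mathsf Y_E(z)=[z\bar E]=z\Exp[-E/z],\qquad y_j(E)=\sum_{z_0\ne0,\infty}\Res_{z=z_0}z^j\,\mathsf Y_E(z)\frac{dz}z .
\]
Expanding at $0$ and $\infty$ shows that $y_j\in\cA$.

\begin{Lemma}\label{lem-DS}
For $f\in\cA$ and $j\in\bZ$ there is $f'\in\cA$ with $\cZ[y_jf]=\fq\,\cZ[f']$.
\end{Lemma}

\begin{proof}
Away from $0$ and $\infty$, the poles of $\mathsf Y_E^{-1}$ are the addable boxes $b$. The poles of $\mathsf Y_E$ are the points $\kappa b$ with $b$ removable. All of them are simple. If $E'=E-Mb$ is obtained by adding $b$, then $N(E')-N(E)=\kappa b\bar E'+E/b$. Therefore
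\begin{equation}\label{eq-DS}
\mathsf w(E')\Res_{z=\kappa b}\mathsf Y_{E'}\frac{dz}z=(-1)^{\rk E-1}\fq\,(\kappa^{1/2}b)^\ell\,\mathsf w(E)\Res_{z=b}\mathsf Y_E^{-1}\frac{dz}z .
\end{equation}
Multiply by $(\kappa b)^jf(E')$ and sum over $E$ and $b$. We obtain the claim, where $f'(E)$ is the sum of the residues at $0$ and $\infty$ of $(\kappa z)^j(\kappa^{1/2}z)^\ell f(E-Mz)\,\mathsf Y_E^{-1}\,dz/z$.
\end{proof}

\subsection{The residue relation}

For $\eta=\pm1$ and $m,n\in\bZ$, put $a_{m,n}=\eta q_1^{m/2}q_2^{n/2}$. Near this point we use the coordinate $y=x/a_{m,n}^2$. Let $\Omega(x)=\kappa(x+x^{-1})/M$. For $m,n>0$ define
\[
R_{m,n}=\Omega(a_{m,n}^2)-\Omega(a_{m,-n}^2)=\sum_{-m<i\le m,\ -n<j\le n}q_1^iq_2^j .
\]

\begin{Definition}\label{def-V}
Let $\cV$ be the space of series $g(a)=\sum_\gamma Q^\gamma g_\gamma(a)$, with $\gamma$ $v$-neutral, $\omega\cdot\gamma\to\infty$ and $g_\gamma\in\bK(a)$, such that:
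\begin{enumerate}
\item $g(a)=g(a^{-1})$;
\item the poles of $g_\gamma$ other than $0,\infty$ are simple, and lie at points $a_{m,n}$ with $mn>0$;
\item for $m,n>0$ and $\eta=\pm1$,
\begin{equation}\label{eq-res}
\lim_{a\to a_{m,n}}(1-y)\,g(a)=\frac{(\eta^\ell\fq)^{mn}}{[R_{m,n}]'}\;g(a_{m,-n}).
\end{equation}
\end{enumerate}
Rational functions of $a$ are identified with their expansions at $a=0$.
\end{Definition}

Relations of this kind go back to Zamolodchikov \cite{zam}; see \cite{yan,sb} for instanton sums. We give a short proof valid for all insertions.

\begin{Proposition}\label{prop-zam}
For every $f\in\cA$ we have $\cZ[f]\in\cV$. Hence $Z/Z_F\in\cV$.
\end{Proposition}

\begin{proof}
Exchanging $\mu$ and $\nu$ gives (1). Poles other than $0,\infty$ can occur only at the points $a_{m,n}$.

We first find the pairs $(\mu,\nu)\neq(\emptyset,\emptyset)$ for which all $y_j(E)$ vanish at $a=a_{m,n}$. In that case $\mathsf Y_E$ has no poles other than $0,\infty$, so $E=a_{m',n'}+a_{m',n'}^{-1}$ for some $m',n'$. Put $q_i=e^{\epsilon_i}$ and compare the quadratic terms:
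\[
(m'\epsilon_1+n'\epsilon_2)^2=(m\epsilon_1+n\epsilon_2)^2-4(|\mu|+|\nu|)\epsilon_1\epsilon_2 .
\]
This forces $(m',n')=\pm(m,-n)$ and $|\mu|+|\nu|=mn>0$. For $m,n>0$, the boxes of $E$ then form the $m\times n$ rectangle with corner $a^{-1}$. So $\mu$ is this rectangle and $\nu=\emptyset$. For this exceptional pair, $N(E)$ specializes to $R_{m,n}$, and the trivial monomial comes from $y^{-1}$. Its term in $\cZ[f]$ has a simple pole, whose residue is the lowest-order term of the right side of \eqref{eq-res}.

Now let $mn\le0$, and let $\Pi[f]$ be the polar part of $\cZ[f]$ at $a_{m,n}$. Suppose $\Pi\ne0$, and let $\Pi_k$ be its first nonzero coefficient in $\fq$. By Lemma \ref{lem-DS}, $\Pi_k$ vanishes on the ideal generated by the $y_j$.

Group the finitely many terms of $\Pi_k$ according to the specialization of $E$. Each group is a functional that vanishes on a power of the corresponding maximal ideal of $\cA$. By the Chinese remainder theorem, each group vanishes on the ideal $(y_j)$ separately. So a group is zero unless all $y_j$ vanish at its point. The remaining pair $(\emptyset,\emptyset)$ has no pole. Hence $\Pi_k=0$, a contradiction.

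For $m,n>0$, apply the same argument to the polar part of
\[
\cZ[f](a)-\frac{(\eta^\ell\fq)^{mn}}{(1-y)[R_{m,n}]'}\,\cZ[f](a_{m,-n}).
\]
The only group that could survive consists of the exceptional pair in the first term and the empty pair in the second. These cancel.

The last assertion follows from Lemma \ref{lem-nek}, because the conditions are linear and $Z$ is defined over $\bK$.
\end{proof}

\begin{Lemma}\label{lem-lead}
If $0\ne g\in\cV$, then the nonzero coefficient $g_\gamma$ with smallest $\omega\cdot\gamma$ is a polynomial in $a+a^{-1}$. Moreover,
\[
g=\sum_\gamma\sum_{m\ge0}c_{\gamma,m}\,Q^\gamma\cZ[\mathsf p_{-1}^m],
\]
with $\omega\cdot\gamma\to\infty$ and finitely many $m$ for each $\gamma$.
\end{Lemma}

\begin{proof}
Since $\omega\cdot\gamma_0>0$, relation \eqref{eq-res} shows that the first coefficient has no poles other than $0,\infty$. It is symmetric by (1). As $\cZ[\mathsf p_{-1}^m]=(a+a^{-1})^m+O(\fq)$, we can remove it and repeat.
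\end{proof}

\subsection{The flux sum preserves the residue relation}

For a flux $\bn_0$ define
\[
B_{\bn_0}=\sum_{\bn\in\bn_0+\bZ D_v}W(\bn)Z^{(1)}_\bn Z^{(2)}_\bn .
\]
The next result is the main step. Its proof cancels terms in pairs by means of residue relations, an idea used for gauge theory on toric surfaces in \cite{bbrt}.

\begin{Theorem}\label{thm-stable}
We have $B_{\bn_0}/Z_F\in\cV$.
\end{Theorem}

\begin{proof}
\emph{Step 1: rewriting the sum.} Put $k=\bn\cdot F\in\bZ$ and $d=\bn\cdot\gamma_0$. Adding $D_v$ to $\bn$ lowers $k$ by $2$ and fixes $d$. The flux condition on $C_1$ reads
\begin{equation}\label{eq-par}
2d\equiv\ell(k+1)\pmod 2 .
\end{equation}
Let $\Omega_i(x)=\kappa_i(x+x^{-1})/M_i$ and
\[
H_k(x)=\Omega(x)-\Omega_1(xq_1^k)-\Omega_2(xq_2^k).
\]
Then $H_{-k}(x)=H_k(x^{-1})$, and for $k\ge0$ formula \eqref{eq-three} gives
\begin{equation}\label{eq-H}
H_k(x)=x\sum_{i,j\ge1,\ i+j\le k}q_1^iq_2^j+x^{-1}\sum_{i,j\ge0,\ i+j<k}q_1^{-i}q_2^{-j}.
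\end{equation}
By \eqref{eq-exp}, for all $k$,
\[
(Z_F)^{(1)}_\bn(Z_F)^{(2)}_\bn/Z_F=(-1)^{k(k-1)/2}\,x^{-k^2/2}\,\kappa^{-(k^3-k)/6}\,[H_k]^{-1}.
\]
With $j=k-1$, the class $L=L_v(\bn)$ is $j\gamma_0+(2j+d)F$. Hence $L^2=2j(j+d)$, which is congruent to $\ell j$ modulo $2$. So \eqref{eq-W} becomes
\[
W(\bn+D_v)/W(\bn)=-\fq^{-j}x^{-2j-d}\kappa^{-j(j+d)}.
\]
Also $\chi_v(\bn)=k(k+d)$. Combining these formulas, up to a $v$-neutral monomial we get
\begin{equation}\label{eq-ghat}
\frac{B_{\bn_0}}{Z_F}=\sum_k\frac{c_k}{[H_k]}\;g_1(aq_1^{k/2})\,g_2(aq_2^{k/2}),\qquad c_k=(\fq\kappa^d)^{k^2/4}a^{dk}.
\end{equation}
Here $k$ runs over one parity class. By Proposition \ref{prop-zam}, $g_1$ and $g_2$ satisfy Definition \ref{def-V} with the parameters $(q_1,q_2/q_1,\fq_1)$ and $(q_1/q_2,q_2,\fq_2)$, where $\fq_i=\fq q_i^d$.

The sum converges because of the factor $\fq^{k^2/4}$. It is symmetric in $a$, as one sees by replacing $k$ with $-k$. Its poles other than $0,\infty$ lie among the points $a_{m,n}$.

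\emph{Step 2: leading coefficients.} Let $T(m,s,n)$ be the term $k=s-m-n$ of \eqref{eq-ghat}, expanded at $a_{m,n}$ in the coordinate $y$. In this term $g_1$ is expanded at its own point with indices $(s,n)$, and $g_2$ at its own point with indices $(m,s)$, in the same coordinate $y$.

There are three sources of poles: $[H_k]^{-1}$, $g_1$ and $g_2$. Each pole contributes a factor $[y^{-1}]^{-1}$ or $[y]^{-1}=-[y^{-1}]^{-1}$. For $g_i$, the first occurs when both indices are positive and the second when both are negative. Using \eqref{eq-H} for $H_k$, we find the following factors for $m,n,s>0$:
\[
\begin{array}{c|c|c|c|c|c}
(m,s,n)&(m,-s,n)&(m,0,n)&(m,s,-n)&(m,-s,-n)&(m,0,-n)\\ \hline
y^{-1},\,y^{-1}&y^{-1},\,y&y^{-1}&y^{-1}&y&\text{none}
\end{array}
\]
If $m,n\ge0$ and $mn=0$, the term $T(m,s,n)$ has the single factor $y^{-1}$ for $s>0$, the single factor $y$ for $s<0$, and none for $s=0$.

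Remove these factors from $T(m,s,n)$ and set $y=1$. If $mn>0$, divide also by $(\eta^\ell\fq)^{mn}/[R_{m,n}]'$. We claim that the result is unchanged by $s\mapsto-s$ and by $n\mapsto-n$.

By \eqref{eq-res} and symmetry, the result is a product of three factors. The first is the product of the values of $g_1$ at $(|s|,-|n|)$ and of $g_2$ at $(|m|,-|s|)$. The second is $\eta^k/[H]'$. Here $H$ is $\Omega-\Omega_1-\Omega_2$, with the three terms evaluated at the indices $(|m|,-|n|)$, $(|s|,-|n|)$ and $(|m|,-|s|)$. Both factors are invariant. The third is the monomial
\[
c_k(a_{m,n})\,(\eta^\ell\fq_1)^{(sn)_+}(\eta^\ell\fq_2)^{(ms)_+}(\eta^\ell\fq)^{-(mn)_+},\qquad u_+=\tfrac12(u+|u|).
\]
Apart from terms in $|sn|$, $|ms|$ and $|mn|$, the exponents of $\fq$, $q_1^d$ and $q_2^d$ in it are
\[
\tfrac14(s^2+m^2+n^2),\qquad\tfrac14(s^2-m^2+n^2),\qquad\tfrac14(s^2+m^2-n^2).
\]
By \eqref{eq-par}, the two reflections change the exponent of $\eta$ by $\ell s(s+1)$ and $\ell n(n+1)$ modulo $2$, and both numbers are even. This proves the claim.

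\emph{Step 3: cancellation.} By symmetry we may assume $m\ge0$, and $n\geq0$ if $m=0$. For $mn\le0$, Step 2 shows that the simple poles of $T(m,s,n)$ and $T(m,-s,n)$ cancel. So \eqref{eq-ghat} is regular at $a_{m,n}$.

Let $m,n>0$, and put $\rho=(\eta^\ell\fq)^{mn}/[R_{m,n}]'$. By Step 2, $(1-y)T(m,0,n)$ and $\rho\,T(m,0,-n)$ agree at $y=1$. For $s>0$ write $T_{\pm\pm}=T(m,\pm s,\pm n)$. It remains to prove that
\begin{equation}\label{eq-pair}
T_{++}+T_{-+}=\frac{\rho}{1-y}\,(T_{+-}+T_{--})+O(1).
\end{equation}
This statement is bilinear in the germs of $g_1$ and $g_2$, and uses only their symmetry and residue relations at the points involved. So we may assume that the two values in the first factor of Step 2 are nonzero. Then, as $y\to1$,
\[
T_{-+}/T_{++}\to-1,\qquad T_{--}/T_{+-}\to-1,\qquad(1-y)T_{++}/T_{+-}\to\rho .
\]
Consider the cross-ratio $T_{++}T_{--}/(T_{-+}T_{+-})$. The contributions of $g_2$, $\Omega_2$ and $\Omega$ cancel in it, and so do the powers of $y$ in the $c_k$. The germs of $g_1$ and $\Omega_1$ at opposite indices are exchanged by $y\mapsto y^{-1}$. So the cross-ratio is invariant under $y\mapsto y^{-1}$, and hence equals $1+O((1-y)^2)$. Since $T_{++}$ has a double pole,
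\[
T_{++}+T_{-+}=T_{++}\,(1+T_{--}/T_{+-})+O(1).
\]
As $T_{+-}+T_{--}$ is regular, this gives \eqref{eq-pair}.
\end{proof}

\section{Proof of the Blowup Equations}\label{sec-proof}

In this section we treat the divisor $\bP^2$, and then prove Theorem \ref{thm-main} and its general consequences.

For an interior point $v$, a \emph{$v$-combination} is a finite linear combination of $Z$ and the sums $B_{\bn_0}$ attached to $v$, with $v$-neutral monomials as coefficients. By Propositions \ref{prop-flop} and \ref{prop-flop2}, a flop along $C$ turns a $v$-combination $G$ into a $v$-combination $G^+$, with
\begin{equation}\label{eq-Gflop}
G/\Zc(Q^C)=G^+/\Zc(Q^{-C}),\qquad G/Z=G^+/Z^+ .
\end{equation}

\subsection{The divisor $\bP^2$}

\begin{Lemma}\label{lem-U1}
Let $f$ be a symmetric function of degree at most $d$. Then
\[
\Zc(\fq)^{-1}\sum_\mu\frac{\fq^{|\mu|}f[\bar I_\mu]}{[N_{\mu\mu}]}
\]
is a polynomial in $\fq$ of degree at most $d$.
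\end{Lemma}

\begin{proof}
Inverting $q_1$ and $q_2$, we may replace $\bar I_\mu$ by $I_\mu$. Denote the resulting average by $\langle f\rangle$. Identity \eqref{eq-DS} also holds in rank one, with $E=I_\mu$, $\ell=0$ and $\mathsf Y_E=z^{1/2}\Exp[-E/z]$.

Multiply it by $(\kappa b)^{j-1/2}f[E']$ with $j\ge1$, sum, and take residues at $0$ and $\infty$. With $e_j$ the elementary symmetric function, we get
\[
(-1)^j\langle e_jf\rangle+\delta_{j,1}\langle f\rangle=\fq\,\langle f'\rangle .
\]
Here $f'$ is the coefficient of $z^0$ in $\kappa^{j-1/2}z^{j-1}f[E-Mz]\Exp[E/z]$. It has degree at most $\deg f+j-1$. The lemma follows by induction on $d$.
\end{proof}

\begin{Proposition}\label{prop-P2}
Let $\Delta$ be primitive. Suppose that $v$ has exactly three neighbors $v_1,v_2,v_3$, and that $v'=2v-v_1$ lies in $\Delta$. Then, for every generic K\"ahler class, the leading class $\beta$ of a nonzero $v$-combination $G$ satisfies $\beta_v\ge0$.
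\end{Proposition}

\begin{proof}
The quadrilateral $v_1v_2v'v_3$ is the polygon of local $\bF_1$. Let $C_1$, $F$ and $C_2=C_1+F$ be the corresponding classes, as in \S\ref{sec-res} with $\ell=1$. The flop of $C_1$ gives the three triangles at $v$, and $C_2$ is the class of a line in $\bP^2$.

For $m\ge0$ define
\[
U_m=a^mZ_F\,\cZ[\mathsf p_{-1}^m]/\Zc(Q^{C_1}),
\]
and put $U_m=1$ for $m<0$. By the proof of Lemma \ref{lem-nek}, for $m\geq0$,
\[
U_m=\frac1{\Zc(Q^{C_1})}\sum_{\mu,\nu}\frac{Q^{|\mu|C_1+|\nu|C_2}f_\nu^2}{[N_{\mu\mu}][N_{\nu\nu}]}\Exp\Big[-\frac{(1+\kappa)x\bar I_\mu I_\nu}M\Big](\bar I_\nu+x\bar I_\mu)^m .
\]
Here $\bar I_\mu$ always comes with a factor $x$. So Lemma \ref{lem-U1} shows that $U_m$ is a power series in $Q^F$ and $Q^{C_2}$ with constant term $1$.

Define a linear map by $\Theta(Q^\beta)=U_{\beta_v}Q^\beta$. It is invertible on every completion in which $F$ and $C_2$ are positive, and the matrix of the inverse $\sum_j(1-\Theta)^j$ does not depend on the completion. It preserves leading terms and commutes with multiplication by $v$-neutral series. Hence it suffices to prove:
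\begin{equation}\label{eq-star}
\Theta^{-1}\big(G/\Zc(Q^{-C_1})\big)\ \text{ involves only classes with }\beta_v\ge0 .
\end{equation}

The K\"ahler classes of all triangulations containing the three triangles at $v$ fill out a convex cone, up to walls. On this cone $-C_1$, $C_2$ and $F$ are positive. The flops inside it involve only $v$-neutral curves. By \eqref{eq-Gflop}, statement \eqref{eq-star} is invariant under these flops, so it is enough to check it for one triangulation.

Extend local $\bF_1$ to a triangulation of $\Delta$ as in \S\ref{sec-vertex}, with a K\"ahler class in ruled position at $v$. We check \eqref{eq-star} for the flop of this triangulation along $C_1$. By \eqref{eq-Gflop}, $G/\Zc(Q^{-C_1})=G^+/\Zc(Q^{C_1})$, where $G^+$ is a $v$-combination on the $\bF_1$ side. By Proposition \ref{prop-zam} and Theorem \ref{thm-stable}, $G^+/Z_F\in\cV$. Lemma \ref{lem-lead} now gives
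\[
G^+/\Zc(Q^{C_1})=\Theta\Big(\sum_\gamma\sum_{m\ge0}c_{\gamma,m}Q^\gamma a^{-m}\Big).
\]
This identity holds in the ring of series in the $Q^\gamma$ with coefficients in $\bK((a))$, where $F$ and $C_2$ are positive. It proves \eqref{eq-star}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Let $\beta$ be the leading class of $G$ for a generic K\"ahler class $\omega$, and fix an interior point $v$. By \eqref{eq-quad}, $G$ is a limit of $v$-combinations in $\cR_\omega$. So we may assume that $G$ is a $v$-combination.

Extend $X$ to a polygon $\Delta_m$ containing $\Delta$ and $2v-\Delta$. Extend the fluxes in any way. By Definition \ref{def-Z}, $G$ is the part of $\varphi$-degree zero of a $v$-combination on the extension. For large $R$, that combination has leading class $\beta$ with respect to $\omega+R\varphi$. We replace $X$, $G$ and $\omega$ by their extensions, keeping $\omega$ generic.

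Consider the path $\omega_s=\omega+sD_v$ for $0\le s\le s_*$, where $s_*$ is the first value at which $v$ ceases to be a vertex of the lower hull. All other lattice points remain vertices. For large $R$, the original polygon remains a union of cells along the path. By genericity, each $\omega_s$ annihilates at most one rational curve class up to scale. So for $s<s_*$ the triangulation changes only by flops, and by \eqref{eq-Gflop} the formal series $G/Z$ does not change.

Let $\beta'$ be the leading class at a generic $s>0$. Then $\omega\cdot\beta\le\omega\cdot\beta'$ and $\omega_s\cdot\beta'\le\omega_s\cdot\beta$. Hence $\beta'_v\le\beta_v$, and it suffices to prove $\beta'_v\ge0$ for $s$ close to $s_*$. There are two cases.

Suppose that, at $s_*$, the point $v$ lies inside a two-dimensional cell. The lattice points of this cell satisfy only one relation, so they are $v$ and the vertices of a triangle. Then Proposition \ref{prop-P2} applies.

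Otherwise $v$ lies inside an edge. Since there is only one relation, this edge has three lattice points, and each adjacent cell has exactly one more. So $\omega_s$ is in ruled position at $v$, with $\omega_*=\omega_{s_*}$. By Proposition \ref{prop-zam} and Theorem \ref{thm-stable}, $G/Z_F\in\cV$. For $s$ close to $s_*$, the leading term of $G$ belongs to its part of lowest $\omega_*$-degree. By Lemma \ref{lem-lead}, that part is $Q^\gamma Z_F$ times a polynomial in $a+a^{-1}$. Its leading monomial is $Q^\gamma a^{-m}$ with $m\ge0$. Thus $\beta'_v=m\ge0$.

For the second assertion, let $\Lambda_\br$ be the sum of the neutral terms of $\wZ_\br/Z$. If $\wZ_\br-\Lambda_\br Z\ne0$, then its leading class is nonnegative, is not neutral, and occurs in $\wZ_\br/Z$. The converse is trivial. \qed

\subsection{Proof of Corollary \ref{cor-classical}}

Every class $\beta$ in $\wZ_\br/Z$ is the sum of some $\beta(\bn)$ and an effective class. By \eqref{eq-W} and nefness,
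\[
-\sum_vb_v\beta_v\ge\sum_vb_v\chi_v(\bn)\ge0 .
\]
So a nonnegative $\beta$ is neutral, and Theorem \ref{thm-main} applies. If the inequality is strict, there are no neutral terms, so $\Lambda_\br=0$. The last assertion follows from Proposition \ref{prop-flop2}. \qed

\subsection{Proof of Theorem \ref{thm-exist}}

The function $\omega_0=-\operatorname{dist}(\,\cdot\,,\partial\Delta)$ is convex. It has the form $-\sum b_vD_v$ with all $b_v>0$, and after flops we may assume that it is nef.

Let $\bn_0$ be the given flux. It is a flux because the indicator function of $c$ is congruent modulo $2$ to $ij$ plus an affine function. We have $|(\bn_0)_e|\le\frac12$ on every edge. So by \eqref{eq-quad} the class $\beta(\bn)-\beta(\bn_0)$ is effective for all $\bn\in\br$. Pairing it with $\omega_0$ gives
\[
\sum_vb_v\chi_v(\bn)\ge\sum_vb_v\chi_v(\bn_0).
\]

We now compute $\chi_v(\bn_0)$. By Serre duality we may take the plus sign. If $v\in c$, no neighbor of $v$ lies in $c$. Then $L_v=K_{D_v}$ and $\chi_v=1$.

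If $v\notin c$, choose an integral linear form $\xi$ which is even on $c-v$ and odd on the other two nonzero cosets. Then $L_v$ is linearly equivalent to $\sum_u\lfloor\xi(u-v)/2\rfloor\,C_{[u,v]}$, where $u$ runs over the neighbors of $v$. For every integral form $\xi'$, the rays on which $\xi'+\xi/2$ is negative form a nonempty proper arc of the fan of $D_v$. By the toric formula for cohomology, $L_v$ is acyclic, so $\chi_v=0$.

By Corollary \ref{cor-classical}, $\br$ satisfies a blowup equation, and it is vanishing if $c$ contains an interior point.

Suppose that $c$ contains no interior point. Every triangle has at least two vertices outside $c$. So the lattice points outside $c$ form a connected subgraph, and it meets $\partial\Delta$. If $\beta(\bn)=\beta(\bn_0)$, then $\bn_e=0$ on all edges of this subgraph, which forces $\bn=\bn_0$. Hence $W(\bn_0)$ is the leading term of $\wZ_\br$, and $\Lambda_\br\ne0$. \qed

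\section{Example: Local del Pezzo Surfaces}

In this section we prove Theorem \ref{thm-dp} and write out the case of $\bP^2$.

\subsection{Proof of Theorem \ref{thm-dp}}

First let $S$ be toric, with $-K$ nef and big. Divide $Z$ by the sum of its neutral terms, so that its neutral part is $1$. This changes nothing if $-K$ is ample.

The $\br$-fields correspond to the classes of $L=L_v(\bn)$ in $\Pic(S)/\bZ K$. Each has a unique representative $L=-C$ with $0\le-K\cdot C<K^2$. We have
\[
\chi(L)=1+\tfrac12(C^2+K\cdot C),\qquad \chi(L+NK)-\chi(L)=-N\,K\cdot C+\tfrac12N(N-1)K^2 .
\]
The last expression is nonnegative. It vanishes only for $N=0$, and for $N=1$ when $K\cdot C=0$. By the Hodge index theorem, $\chi(L)\le0$ unless $C=0$.

We apply Corollary \ref{cor-classical} to the nef class $-S$. If $C=0$, it gives a vanishing equation. If $\chi(L)=0$, it gives a blowup equation. In that case $\Lambda_\br$ is the neutral part of $\wZ_\br$, which is $W(\bn)$ or $W(\bn)+W(\bn+S)=(1-\kappa Q^C)W(\bn)$. If $\chi(L)<0$, the same one or two monomials are the terms of $\wZ_\br/Z$ with $S\cdot\beta=-\chi(L)>0$. They do not cancel since $C\neq0$, so there is no blowup equation.

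Now let $S$ be any del Pezzo surface with $K^2\geq3$. Its refined partition function is the K-theoretic stable pair series of \cite{no}, taken equivariantly for the scaling of the fibers. The surface $S$ is a deformation of a toric surface $S_0$ with $-K$ nef and big. Let $X'$ be an extension of the canonical bundle of $S_0$ to some $\Delta_m$.

The stable pair spaces of $X'$ are compact. So their equivariant series does not depend on the weights of $A$ \cite{no}. By the K-theoretic DT/PT correspondence \cite{klt}, it equals $Z(X')$. The factorization in the proof of Lemma \ref{lem-ext} also holds for the equivariant vertex sum. Hence the equivariant series of local $S_0$, divided by its neutral part, is the series $Z$ used above.

Restrict to the scaling of the fibers, whose fixed loci are compact. By deformation invariance, the series of local $S_0$ becomes that of local $S$, and the latter has neutral part $1$. So local $S$ has partition function $Z$, and the toric case applies. \qed

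\subsection{The local $\bP^2$ model}\label{sec-p2}

Let $Q$ record the degree. The three $\br$-fields consist of the fluxes of degree $k=3N+r$, with $r=\frac12,-\frac12,\frac32$. Theorem \ref{thm-dp} and \eqref{eq-W} give:

\begin{Corollary}
The refined partition function of local $\bP^2$ satisfies
\begin{multline*}
\sum_{N\in\bZ}(-1)^N(-Q)^{\frac{N(3N+2r)}2}\,\kappa^{\frac{N(12N^2+12Nr+4r^2-3)}8}\,
Z\Big(q_1,\frac{q_2}{q_1};Qq_1^{3N+r}\Big)Z\Big(\frac{q_1}{q_2},q_2;Qq_2^{3N+r}\Big)\\
=\begin{cases}Z(q_1,q_2;Q),&r=\pm\frac12,\\[2pt] 0,&r=\frac32.\end{cases}
\end{multline*}
\end{Corollary}

As anticipated in \cite{hsw}, these equations determine $Z=\sum z_dQ^d$ from $z_0=1$. Indeed, at order $Q^d$ they form a linear system for $z_d$, $z_d^{(1)}$ and $z_d^{(2)}$, whose determinant is $\pm([q_1^d][q_2^{3d}]-[q_2^d][q_1^{3d}])\neq0$.

As a check, take the known value $z_1=(\kappa+1+\kappa^{-1})/([q_1][q_2])$. Then \eqref{eq-three} gives
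\[
q_1^{1/2}z_1^{(1)}+q_2^{1/2}z_1^{(2)}=z_1-\kappa^{-1/2}.
\]
The missing $\kappa^{-1/2}$ is supplied by the term $N=-1$ of the equation with $r=\frac12$.

\section{Example: a Threefold without Unity Equations}\label{sec-13}

In this section we show that the existence of unity equations cannot be added to Theorem \ref{thm-exist}.

Let $\Delta$ be the triangle with vertices $(0,0)$, $(3,1)$ and $(-1,4)$. It is primitive, and its interior points are
\[
(0,1),\ (2,1),\ (0,3),\qquad(1,1),\ (1,2),\ (0,2).
\]
The function $i^2+ij+j^2$ defines a unimodular triangulation. It divides the triangle spanned by the interior points into four, and joins each vertex of $\Delta$ to four interior points. The first three interior points have valence $4$, and the other three have valence $5$. The threefold $X$ is a crepant resolution of $\bC^3/\bZ_{13}$, and its toric diagram has six loops.

\begin{Proposition}
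Every $\br$-field of $X$ satisfies a vanishing equation.
\end{Proposition}

\begin{proof}
Subtracting affine functions, we may assume that a K\"ahler class $\omega$ and the flux $\bn$ vanish at the three vertices. Then $\omega=-\sum b_vD_v$ with all $b_v>0$. Since $K_{D_v}^2=12-\operatorname{val}(v)$, formula \eqref{eq-chi} gives
\[
\sum_vb_v\chi_v(\bn)=\frac12\sum_e(\omega\cdot C_e)\,\bn_e^2+\frac18\sum_vb_v\big(\operatorname{val}(v)-4\big)>0 .
\]
The claim follows from Corollary \ref{cor-classical}.
\end{proof}

\end{document}
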